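\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[british]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Kb}{\mathcal{K}_{\mathrm{blue}}}
\newcommand{\dred}{\deg_{\mathrm{red}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bp}{\bar p}
\newcommand{\bq}{\bar q}

\title{The Ramsey number of the $k$th power of a path is $(k+1)n+O(1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Allen, Brightwell and Skokan showed that the Ramsey number of the $k$th power of an $n$-vertex path lies between roughly $(k+1)n$ and $(2k+2+\frac{2}{k+1})n$. They conjectured that the lower bound is asymptotically correct, and this was later confirmed for $k=2$.

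We prove the conjecture for all $k\ge2$, with an error term that does not depend on $n$. We also show that for large $k$ this term is exponential in $k$. More generally, every $n$-vertex graph $H$ of bounded degree and sublinear bandwidth has Ramsey number at most $(\chi(H)+o(1))n$. This is best possible and settles a second conjecture of the same authors.
\end{abstract}
\maketitle

\section{Introduction}

The Ramsey number $R(F,H)$ is the least $N$ such that every red and blue colouring of the edges of $K_N$ contains a red copy of $F$ or a blue copy of $H$. We write $R(H)=R(H,H)$. One of the first families for which these numbers were determined is that of paths: Gerencs\'er and Gy\'arf\'as~\cite{GG} proved that $R(P_n)=\lfloor(3n-2)/2\rfloor$. Chv\'atal, R\"odl, Szemer\'edi and Trotter~\cite{CRST} later showed that $R(H)=O_\Delta(n)$ for all $n$-vertex graphs $H$ of maximum degree at most $\Delta$. Graham, R\"odl and Ruci\'nski~\cite{GRR} proved that the implied constant has to be exponential in $\Delta$.

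Allen, Brightwell and Skokan~\cite{ABS} discovered that this growth is caused by expansion. The \emph{bandwidth} of $H$ is the least $b$ for which $V(H)$ can be ordered so that adjacent vertices are at most $b$ positions apart. They proved that $R(H)\le(2\chi(H)+4)n$ if $H$ has bounded degree and bandwidth $o(n)$, and conjectured that $2\chi(H)+4$ can be replaced by $\chi(H)+O(1)$.

The basic examples of such graphs are the $k$th powers $P_n^k$ and $C_n^k$, which arise from the $n$-vertex path and cycle by joining all vertices at distance at most $k$. For $k\ge2$ it was shown in~\cite{ABS} that
\[
(k+1)^2\Big\lfloor\frac n{k+1}\Big\rfloor-2k\;\le\;R(P_n^k)\;\le\;\Big(2k+2+\frac2{k+1}+o(1)\Big)n,
\]
and the lower bound was conjectured to be asymptotically tight. Simpler versions of the problem, in which one looks for disjoint cliques inside a connected monochromatic subgraph, were solved by Gy\'arf\'as and S\'ark\"ozy~\cite{GS} and by Roberts~\cite{Rob}. Allen, Mergoni Cecchelli, Roberts and Skokan~\cite{AMRS} then settled the case $k=2$, showing in particular that $R(P_{3t}^2)=R(C_{3t}^2)=9t-3$ for large $t$. To our knowledge, the gap of a factor of about two has remained for all $k\ge3$.

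Our main result closes this gap up to an additive constant. The lower bound comes from the colouring in Figure~\ref{fig:colouring}.

\begin{theorem}\label{thm:main}
For every $k\ge2$ there is $n_0$ such that for all $n\ge n_0$,
\[
(k+1)^2\Big\lfloor\frac n{k+1}\Big\rfloor-2k-1+R\big(K_{\lfloor k/2\rfloor+1},K_{\lceil k/2\rceil+1}\big)
\;\le\;R(P_n^k)\;\le\;(k+1)^2\Big\lceil\frac n{k+1}\Big\rceil+2^{6k}.
\]
If $k+1$ divides $n$, then the same bounds hold for $R(C_n^k)$.
\end{theorem}

By the bound of Erd\H os~\cite{Erd}, the Ramsey number on the left is at least $2^{k/4}$. Hence $R(P_n^k)=(k+1)n+2^{\Theta(k)}$ when $k$ is large and $n\ge n_0(k)$. For $k=2$ and $n=3t$, the lower bound equals the true value $9t-3$.

\begin{figure}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|cccc}
 & $X_{i'}$ & $Y_{j'}$ & $W$ & $Z$\\\hline
$X_i$ & red if $i=i'$, otherwise blue & $A_{ij'}$ & blue & red\\
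$Y_j$ & $A_{i'j}$ & blue if $j=j'$, otherwise red & red & blue
\end{tabular}
\caption{The colours of the edges between and inside sets $X_1,\dots,X_k$, $Y_1,\dots,Y_k$, $W$ and $Z$. Here $A$ is a $k\times k$ matrix whose entries are red or blue. No colour is prescribed for edges inside $W\cup Z$. The construction of~\cite{ABS} is of this form with $Z=\emptyset$, and that of~\cite{AMRS} has $k=2$ and $|Z|=1$.}
\label{fig:colouring}
\end{figure}

Our method also proves the conjecture on graphs of small bandwidth, and it gives the asymptotics for powers of cycles of all lengths.

\begin{theorem}\label{thm:bandwidth}
For all $\Delta\in\mathbb N$ and $\xi>0$ there are $\beta>0$ and $n_0$ such that every graph $H$ on $n\ge n_0$ vertices with maximum degree at most $\Delta$ and bandwidth at most $\beta n$ satisfies $R(H)\le(\chi(H)+\xi)n$.
\end{theorem}

\begin{theorem}\label{thm:cycles}
For every $k\ge2$ we have $R(C_n^k)=(k+1+o(1))n$ as $n\to\infty$.
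\end{theorem}

Since $\chi(P_n^k)=k+1$, Theorem~\ref{thm:bandwidth} is sharp for every chromatic number at least $3$. Planar graphs of bounded degree have bandwidth $o(n)$~\cite{BPTW}, so their Ramsey numbers are at most $(4+o(1))n$. The planar graph $P_n^3$ shows that the constant $4$ cannot be lowered.

The proofs use linear programming duality, as Allen, B\"ottcher, Lang, Skokan and Stein~\cite{ABLSS} did to partition $2$-coloured graphs into three monochromatic cycles. We explain the connection in Section~\ref{sec:outline}.

\subsection*{Organization}
Section~\ref{sec:outline} sketches the argument and Section~\ref{sec:prelim} collects the tools. In Section~\ref{sec:main} we state three lemmas and derive the theorems from them. These lemmas find a suitable component, allocate vertices to it, and treat the extremal colourings. They are proved in Sections~\ref{sec:components}, \ref{sec:allocation} and~\ref{sec:extremal}. We close with open problems in Section~\ref{sec:remarks}.

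\section{Proof outline}\label{sec:outline}

Following \L uczak~\cite{Luc}, long monochromatic cycles are usually obtained from matchings in monochromatic components of a reduced graph. In~\cite{ABLSS} these matchings are fractional. By linear programming duality, each choice of components that lacks a robust fractional matching has a certificate, namely a stable set with few neighbours. The certificates for the different choices are then compared. They turn out to coexist only in certain extremal colourings, which are treated separately.

We use duality in a similar way, with cliques of order $r=k+1$ in place of edges. Components now consist of $r$-cliques, and the certificates are fractional vertex covers. A clique of order $r+1$ takes the role that an odd cycle has in~\cite{ABLSS}.

As in~\cite{ABS}, we first split the reduced graph into large monochromatic cliques. We group the red ones into parts $X_i$ according to their red component, and the blue ones into parts $Y_j$. Almost all edges between different red parts are blue, and vice versa. Suppose that no component has a fractional tiling of weight $t$. Then, roughly speaking, there are at most $k$ red parts and $k$ blue parts of size at least $t$, and the remaining parts are small in total. Bounding the red and the blue parts separately loses a factor of two.

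The new step is to bound them together. Let $\rho_{ij}$ be the red density between $X_i$ and $Y_j$. Red neighbours of a vertex of $X_i$ in different blue parts form a red clique, which can be completed to an $r$-clique inside $X_i$. Testing the cover of the component of $X_i$ against these cliques, and arguing in the same way for $Y_j$, we obtain
\[
|X_i|\le\Big(r-\sum_j\rho_{ij}\Big)t\qquad\text{and}\qquad|Y_j|\le\Big(r-\sum_i(1-\rho_{ij})\Big)t
\]
up to small errors. When these inequalities are added, the densities cancel. The large parts therefore contain at most $(2kr-k^2)t=(r^2-1)t$ vertices, and the small parts contribute at most $t$ more. Equality can only be approached by colourings that resemble Figure~\ref{fig:colouring}. For those, we show that all but $2^{6k}$ vertices can be put to use, and apply the blow-up lemma.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
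In a \emph{coloured graph}, two vertices may be joined by a red edge, a blue edge, both, or neither. Minimum degree refers to the underlying simple graph. A vertex is \emph{red to} a set if it has red edges to all vertices of the set. We write $\dred(u,S)$ for the number of red neighbours of $u$ in $S$. An \emph{$r$-clique} is a set of $r$ pairwise adjacent vertices. Definitions made for one colour also apply to the other. For a function $w$ on vertices we put $w(S)=\sum_{v\in S}w(v)$. Constants in a hierarchy $a\ll b$ are chosen from right to left.

We use the bound $R(K_s)\le4^s$. We also use the following consequence of the K\H ov\'ari--S\'os--Tur\'an theorem~\cite{KST}: if $1/s\ll\delta,1/r$, then a subgraph of $K_{s,s}$ that contains no $K_{r-1,r-1}$ has at most $\delta s^2$ edges.

\subsection{Fractional tilings}
Fix $r\ge2$ and a coloured graph with vertex set $V$.

\begin{definition}[Components]
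Two red $r$-cliques are \emph{adjacent} if they share $r-1$ vertices. A \emph{red component} is a maximal family of red $r$-cliques that is connected under this relation. It is \emph{rich} if one of its members lies in a red $(r+1)$-clique.
\end{definition}

Note that all $r$-subsets of a red clique belong to the same component.

A \emph{fractional tiling} of a component $\K$ assigns non-negative weights to the members of $\K$ so that each vertex receives total weight at most $1$. Let $\nu(\K)$ be the largest total weight of a fractional tiling. A \emph{cover} of $\K$ is a function $w\colon V\to[0,\infty)$ with $w(K)\ge1$ for all $K\in\K$. By linear programming duality,
\begin{equation}\label{eq:dual}
\nu(\K)=\min\{w(V): w\text{ is a cover of }\K\}.
\end{equation}

A \emph{random transversal} of a family of disjoint sets consists of one vertex from each set, chosen uniformly and independently.

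\begin{lemma}\label{lem:multi}
Let $V_1,\dots,V_\ell$ be disjoint non-empty vertex sets, where $\ell\ge r$. Suppose that between any two of them at most a $\xi$-fraction of the pairs are not blue edges, and that $2r^2\ell^r\xi<1$. Then there is a blue component $\K$ such that a random transversal of any $r$ of these sets lies in $\K$ with probability at least $1-2r^2\ell^r\xi$.
\end{lemma}

\begin{proof}
Let $K$ be a random transversal of $V_1,\dots,V_r$. For an $r$-set $I\subseteq[\ell]$, let $K_I$ be an independent random transversal of $\{V_i:i\in I\}$. With probability at least $1-2r^2\xi$, any two vertices of $K\cup K_I$ from different sets are joined in blue. In that case we can turn $K$ into $K_I$ by exchanging one vertex at a time, never using two vertices of the same set. So $K$ and $K_I$ lie in the same blue component. Now fix an outcome of $K$ for which the conditional failure probabilities, summed over all $I$, are at most $2r^2\ell^r\xi$.
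\end{proof}

\begin{lemma}\label{lem:round}
Let $p_1,\dots,p_\ell\in[0,1]$ have sum $z$. Then there is a random set $J\subseteq[\ell]$ with $\Prob(j\in J)=p_j$ for all $j$ and $\lfloor z\rfloor\le|J|\le\lceil z\rceil$.
\end{lemma}

\begin{proof}
Place half-open intervals of lengths $p_1,\dots,p_\ell$ end to end. Let $J$ index those that meet a uniformly random translate of $\mathbb Z$.
\end{proof}

\subsection{Regularity}
A pair $(U,U')$ of disjoint vertex sets is \emph{$(\eps,d)$-regular} if its density is at least $d$ and differs by at most $\eps$ from the density of $(S,S')$ whenever $S\subseteq U$ and $S'\subseteq U'$ satisfy $|S|\ge\eps|U|$ and $|S'|\ge\eps|U'|$. It is \emph{$(\eps,d)$-super-regular} if, in addition, every vertex of the pair is adjacent to at least a $d$-fraction of the other side.

We apply the degree form of the regularity lemma (see~\cite{KS}) to complete graphs.

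\begin{lemma}[Regularity lemma]\label{lem:reg}
Let $1/N\ll1/M\ll\eps,1/m_0\ll d$, and colour the edges of $K_N$ red and blue. Then there are disjoint clusters $V_1,\dots,V_m$ of a common size $L\ge(1-\eps)N/m$, where $m_0\le m\le M$, and a subgraph $G'$ on their union with the following properties.
\begin{enumerate}[(a)]
\item $G'$ has minimum degree at least $(1-3d)N$ and has no edges inside clusters.
\item In each colour, every pair of clusters is either empty or $(\eps,d)$-regular in $G'$.
\end{enumerate}
\end{lemma}

The \emph{reduced graph} $\G$ is the coloured graph on $[m]$ in which $ij$ has a given colour if $G'$ contains edges of that colour between $V_i$ and $V_j$. By~(a), we have $\delta(\G)\ge(1-3d)m$.

We need two forms of the blow-up lemma. The first follows from~\cite[Lemma~7.1]{ABHKP} by padding $H$ with isolated vertices and using these as buffer vertices. The second is a special case of the original lemma of Koml\'os, S\'ark\"ozy and Szemer\'edi~\cite{KSS}.

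\begin{lemma}\label{lem:embed}
Let $\eps\ll d,\xi,1/\Delta$ and $1/L\ll\eps,1/m$. Let $V_1,\dots,V_m$ be disjoint sets of size $L$ in a graph $G$. Let $F$ be a graph on $[m]$ such that $(V_i,V_j)$ is $(\eps,d)$-regular for all $ij\in E(F)$. Suppose that $H$ has maximum degree at most $\Delta$ and a homomorphism to $F$ in which each vertex has at most $(1-\xi)L$ preimages. Then $H\subseteq G$.
\end{lemma}

\begin{lemma}\label{lem:blowup}
Let $\eps\ll d,1/r,1/\Delta$. Let $V_1,\dots,V_r$ be disjoint sets of size $t$ in a graph $G$, any two of which form an $(\eps,d)$-super-regular pair. Then $G$ contains every $r$-partite graph with classes of size $t$ and maximum degree at most $\Delta$.
\end{lemma}

\section{Main lemmas and proof of the main theorems}\label{sec:main}

From now on $r=k+1$. We begin with the colourings that need separate treatment.

\begin{definition}[Extremal colourings]\label{def:extremal}
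A \emph{pattern} is a $k\times k$ matrix $A$ with entries red and blue that has a blue entry in every row and a red entry in every column. Put
\[
e_i=1+|\{j:A_{ij}\text{ is blue}\}|\qquad\text{and}\qquad f_j=1+|\{i:A_{ij}\text{ is red}\}|.
\]
A coloured graph on $m$ vertices is \emph{$\eta$-extremal} if there are a pattern $A$ and disjoint vertex sets $X_1,\dots,X_k,Y_1,\dots,Y_k,W$ such that
\begin{enumerate}[(a)]
\item $|X_i|=(e_i\pm\eta)m/r^2$, $|Y_j|=(f_j\pm\eta)m/r^2$ and $|W|=(1\pm\eta)m/r^2$, and
\item at most $\eta m^2$ edges are \emph{wrong}, meaning that Figure~\ref{fig:colouring} prescribes the other colour for them.
\end{enumerate}
\end{definition}

This definition is symmetric in the two colours. Every pattern satisfies
\begin{equation}\label{eq:pattern}
2\le e_i,f_j\le r\qquad\text{and}\qquad\sum_ie_i+\sum_jf_j+1=k^2+2k+1=r^2 .
\end{equation}

The first lemma is the heart of the paper.

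\begin{lemma}[Finding components]\label{lem:components}
Let $r\ge2$ and $1/m,\eps\ll\gamma\ll\eta\ll1/r$. Let $\G$ be a coloured graph on $m$ vertices with $\delta(\G)\ge(1-\eps)m$.
\begin{enumerate}[(i)]
\item There is a rich monochromatic component $\K$ with $\nu(\K)\ge(1-\eta)m/r^2$.
\item If $r\ge3$ and $\G$ is not $\eta$-extremal, then there is a monochromatic component $\K$ with $\nu(\K)\ge(1+\gamma)m/r^2$.
\end{enumerate}
\end{lemma}

The second lemma turns a fractional tiling into a homomorphism. Say that an $n$-vertex graph $H$ is an \emph{$(r,\beta)$-strip} if it has a vertex order of bandwidth at most $\beta n$ and a proper colouring with colours $1,\dots,r+1$ in which colour $r+1$ occurs only among the first $\beta n$ vertices.

\begin{lemma}[Allocation]\label{lem:allocation}
Let $1/n\ll\beta\ll1/m,\xi,1/r$, and let $\K$ be a red component of a coloured graph on $m$ vertices. Suppose that
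\begin{enumerate}[(a)]
\item $\K$ is rich and $H$ is an $(r,\beta)$-strip on $n$ vertices, or
\item $H=C_n^{r-1}$ and $r$ divides $n$.
\end{enumerate}
Then $H$ has a homomorphism to the red graph in which each vertex has at most $(1+\xi)n/(r\nu(\K))$ preimages.
\end{lemma}

\begin{lemma}[Extremal case]\label{lem:extremal}
Let $k\ge2$ and $1/t\ll\eta\ll1/k$. Every $\eta$-extremal red and blue colouring of the complete graph on $r^2t+2^{6k}$ vertices contains a monochromatic copy of $C_{rt}^k$.
\end{lemma}

We now deduce the theorems.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the lower bound, put $t=\lfloor n/r\rfloor$. Let $A$ be a circulant pattern with $\lfloor k/2\rfloor$ red entries in each row and column, so that $e_i=r-\lfloor k/2\rfloor$ and $f_j=r-\lceil k/2\rceil$. Take disjoint sets with
\[
|X_i|=e_it-1,\quad|Y_j|=f_jt-1,\quad|W|=t-1,\quad|Z|=R\big(K_{\lfloor k/2\rfloor+1},K_{\lceil k/2\rceil+1}\big)-1,
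\]
and colour as in Figure~\ref{fig:colouring}. Colour the edges inside $Z$ so that its red cliques have at most $\lfloor k/2\rfloor$ vertices and its blue cliques at most $\lceil k/2\rceil$. Colour the remaining edges arbitrarily. By~\eqref{eq:pattern}, the number of vertices is one less than the claimed bound.

Consider a red $r$-clique $K$. If $K$ meets $X_i$, then $K\setminus X_i$ either lies in $Z$ or consists of at most one vertex from each $Y_j$ with $A_{ij}$ red. In both cases $|K\cap X_i|\ge e_i\ge2$. If $K$ meets no $X_i$, then $K\setminus W$ lies in $Z$ or in $\bigcup_jY_j$. It then has at most $k$ vertices, and so $K$ meets $W$.

Suppose that there is a red $P_n^k$, and call a set of $r$ consecutive vertices a \emph{window}. If some window meets $X_i$, then it does so in at least two vertices, and hence the neighbouring windows meet $X_i$ as well. So all windows do. As there are $t$ disjoint windows, we get $|X_i|\ge e_it$, which is false. Therefore every window meets $W$, which contradicts $|W|<t$. The argument for blue is symmetric. Since $P_n^k\subseteq C_n^k$, the bound holds for $C_n^k$ too.

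For the upper bounds, note that $P_n^k\subseteq C_{rt}^k$ for $t=\lceil n/r\rceil$. So we may assume that $n=rt$, and it suffices to find a monochromatic $C_n^k$ in any colouring of $K_N$, where $N=rn+2^{6k}$. Choose
\[
1/n\ll1/M\ll\eps,1/m_0\ll d\ll\gamma\ll\eta\ll1/k,
\]
apply Lemma~\ref{lem:reg}, and let $\G$ be the reduced graph.

If $\G$ is $\eta$-extremal, replace each vertex of the sets in Definition~\ref{def:extremal} by its cluster. At most $3dN^2$ edges are missing from $G'$, so the colouring of $K_N$ is $2\eta$-extremal, and Lemma~\ref{lem:extremal} finishes the proof.

Otherwise, Lemma~\ref{lem:components}(ii) gives a monochromatic component with $\nu(\K)\ge(1+\gamma)m/r^2$. By Lemma~\ref{lem:allocation}(b), there is a homomorphism from $C_n^k$ to the corresponding colour class of $\G$ in which each vertex has at most
\[
\frac{1+\gamma/4}{1+\gamma}\cdot\frac{rn}m\le(1-\gamma/4)L
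\]
preimages. Now Lemma~\ref{lem:embed} yields the required copy of $C_n^k$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:bandwidth} and~\ref{thm:cycles}]
Fix $r\ge2$, $\Delta$ and $\xi$, and choose
\[
1/n\ll\beta\ll1/M\ll\eps,1/m_0\ll d\ll\eta\ll\xi,1/r,1/\Delta.
\]
We claim that $R(H)\le(r+\xi)n$ for every $(r,\beta)$-strip $H$ on $n$ vertices with maximum degree at most $\Delta$. Apply Lemma~\ref{lem:reg} to a colouring of $K_N$ with $N=\lfloor(r+\xi)n\rfloor$. By Lemmas~\ref{lem:components}(i) and~\ref{lem:allocation}(a), there is a homomorphism from $H$ to a colour class of $\G$ in which each vertex has at most
\[
\frac{1+\eta}{1-\eta}\cdot\frac{rn}m\le(1-\eta)L
\]
preimages. So the claim follows from Lemma~\ref{lem:embed}.

Theorem~\ref{thm:bandwidth} is trivial if $\chi(H)=1$. Otherwise it follows from the claim with $r=\chi(H)\le\Delta+1$.

For Theorem~\ref{thm:cycles}, the lower bound is given by Theorem~\ref{thm:main}. For the upper bound, write $n=rt+h$ with $0\le h<r$ and identify $V(C_n^k)$ with $\mathbb Z_n$. The order $0,1,-1,2,-2,\dots$ has bandwidth at most $2k$. Starting at $0$, colour along the cycle with $h$ runs $1,\dots,r+1$ followed by $t-h$ runs $1,\dots,r$. This shows that $C_n^k$ is an $(r,\beta)$-strip, and so the claim applies.
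\end{proof}

\section{Finding components: The proof of Lemma~\ref{lem:components}}\label{sec:components}

Choose $s$ and $\delta$ with $1/m,\eps\ll1/s\ll\delta\ll\gamma$, and let $V=V(\G)$. We treat the two statements together for as long as possible.
\begin{itemize}
\item For~(i), put $t=(1-\eta/2)m/r^2$ and call the rich components \emph{admissible}.
\item For~(ii), put $t=(1+3\gamma)m/r^2$ and call all components \emph{admissible}.
\end{itemize}
Assume that the required component does not exist. We shall derive a contradiction for~(i), and show that $\G$ is $\eta$-extremal for~(ii). By~\eqref{eq:dual},
\begin{equation}\label{eq:cover}
\text{every admissible component has a cover $w$ with $w(V)\le(1-\gamma)t$.}
\end{equation}
For any random vertex set $K$ we have $\Prob(K\in\K)\le\E\,w(K)$. Hence, for admissible $\K$,
\begin{equation}\label{eq:test}
\text{if $\Prob(v\in K)\le1/t$ for all $v\in V$, then $\Prob(K\in\K)\le1-\gamma$.}
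\end{equation}

There are two kinds of error terms. A quantity is \emph{negligible} if it tends to $0$ as $\delta\to0$ with $\gamma$ and $r$ fixed. In particular, negligible quantities are much smaller than $\gamma$. We write $o(1)$ for a quantity that tends to $0$ as $\gamma\to0$ with $r$ fixed. The notation $x\lesssim y$ means $x\le y+o(1)$, and $x\approx y$ means $x=y+o(1)$.

\subsection{Red and blue parts}
Every set of at least $\delta m$ vertices contains $4^s$ pairwise adjacent vertices, and hence a monochromatic $s$-clique. So we can cover all but $\delta m$ vertices with disjoint monochromatic $s$-cliques, which we call \emph{blocks}. Label each block with a colour in which it is complete.

The $r$-subsets of a red block lie in one red component, and this component is rich. A \emph{red class} is the union of all red blocks that belong to a given red component. A red $K_{r-1,r-1}$ between two red blocks spans a red clique that joins their components. Thus there are at most $\delta s^2$ red edges between any two blocks from different red classes.

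Merge the red classes of size less than $\gamma t$ into sets of size between $\gamma t$ and $2\gamma t$, discarding fewer than $\gamma t$ vertices. These sets and the remaining red classes are the \emph{red parts} $X_1,X_2,\dots$. Define the \emph{blue parts} $Y_1,Y_2,\dots$ in the same way. There are at most $2r^2/\gamma$ parts in total. Call a pair of vertices \emph{bad} if it is a non-edge, a red edge between different red parts, or a blue edge between different blue parts. There are at most $3\delta m^2$ bad pairs.

Put $x_i=|X_i|/t$ and $y_j=|Y_j|/t$. A part is \emph{big} if it has at least $t$ vertices, and \emph{small} otherwise. Note that every big part is a class. Let $p$ and $q$ be the numbers of big red and big blue parts, and put
\[
\bp=r-p\qquad\text{and}\qquad\bq=r-q.
\]
Let $X_*$ and $Y_*$ be the unions of the small red parts and of the small blue parts, and put $x_*=|X_*|/t$ and $y_*=|Y_*|/t$. Every claim below also holds with the colours exchanged.

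Suppose that there are at least $r$ red parts. By Lemma~\ref{lem:multi}, there is a blue component $\Kb$ that contains a random transversal of any $r$ red parts with all but negligible probability. If there are more than $r$ red parts, then a random transversal of $r+1$ of them shows that $\Kb$ is rich.

\begin{claim}\label{cl:few}
Either $x_*<\bp$, or $\bp=x_*=0$ and $\Kb$ is not admissible.
\end{claim}

\begin{proof}
Suppose that $x_*\ge\bp$, that is, $\sum_i\min\{1,x_i\}\ge r$. Then there are at least $r$ red parts. By Lemma~\ref{lem:round}, we can choose exactly $r$ of them at random so that $X_i$ is chosen with probability at most $\min\{1,x_i\}$. A random transversal of the chosen parts contains each vertex with probability at most $1/t$. By~\eqref{eq:test}, $\Kb$ is not admissible. So it is not rich, and there are exactly $r$ red parts. All of them must be big.
\end{proof}

In particular, $\sum_i\min\{1,x_i\}\le r$ and $\sum_j\min\{1,y_j\}\le r$.

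\subsection{The main inequality}
For a big red part $X_i$, define
\[
D_i=\frac1{|X_i|}\sum_{u\in X_i}\sum_j\min\Big\{1,\frac{\dred(u,Y_j)}t\Big\},
\]
where $j$ runs over all blue parts. Define $D'_j$ for a big blue part $Y_j$ symmetrically.

\begin{claim}\label{cl:own}
Every big red part satisfies $x_i\lesssim r-D_i$.
\end{claim}

\begin{proof}
The red component of the class $X_i$ is rich, so it has a cover $w$ as in~\eqref{eq:cover}. Order each block of $X_i$ by non-decreasing weight. Let $Y$ be the union of all blue parts.

Consider pairs $(u,T)$, where $u\in X_i$ is red to $T\subseteq Y$, and $T$ consists of at most $r$ vertices from distinct parts. Call $(u,T)$ \emph{good} if $T$ is a red clique and at least $r$ vertices that precede $u$ in its block are red to $T$. These $r$ vertices then form a red clique with $T$, and all $r$-subsets of this clique lie in the component of $X_i$. Hence
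\begin{equation}\label{eq:good}
(r-|T|)\,w(u)+w(T)\ge1\qquad\text{for every good pair $(u,T)$.}
\end{equation}
If $T$ is not a red clique, then it contains a bad pair. Moreover, for fixed $T$, the second condition fails for at most $r$ vertices $u$ in each block. So for each $\ell\le r$, at most $(3\delta+r/s)|X_i|m^\ell$ pairs with $|T|=\ell$ are not good.

For each $u\in X_i$ we now define a random set $T_u$. Let $p_j=\min\{1,\dred(u,Y_j)/t\}$ if $\dred(u,Y_j)\ge\gamma^2t$, and let $p_j=0$ otherwise. Then $\sum_jp_j\le r$. Choose $J$ by Lemma~\ref{lem:round}, and let $T_u$ consist of a uniformly random red neighbour of $u$ in $Y_j$ for each $j\in J$. Then
\[
|T_u|\le r,\qquad\Prob(v\in T_u)\le1/t,\qquad\Prob(T_u=T)\le(\gamma^2t)^{-|T|}
\]
for all $v$ and $T$. Since there are at most $2r^2/\gamma$ parts, the average of $\E|T_u|$ over $u\in X_i$ is $D_i+o(1)$.

By the count above, the probability that $(u,T_u)$ is not good has negligible average over $u\in X_i$. So it is at most $\gamma/2$ for all $u$ in a set $X'\subseteq X_i$ with $|X'|\ge(1-\gamma)|X_i|$. For $u\in X'$, taking expectations and using~\eqref{eq:good} and~\eqref{eq:cover} gives
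\[
(r-\E|T_u|)\,w(u)\ge1-\frac\gamma2-\frac{w(Y)}t\ge\frac\gamma2+\frac{w(X_i)}t .
\]
Divide by $r-\E|T_u|$, which must be positive, and sum over $X'$. This yields
\[
\sum_{u\in X'}\frac1{r-\E|T_u|}\le\frac{w(X_i)}{\gamma/2+w(X_i)/t}<t.
\]
By the Cauchy--Schwarz inequality,
\[
|X'|^2\le t\sum_{u\in X_i}(r-\E|T_u|)=t\,|X_i|\,(r-D_i+o(1)).
\]
As $x_i\le2r^2$, the claim follows.
\end{proof}

Let $\rho_{ij}$ and $\rho'_{ij}$ be the red and the blue density between $X_i$ and $Y_j$. Then $\rho_{ij}+\rho'_{ij}\ge1$ up to a negligible error. For big parts $X_i$ and $Y_j$, put
\[
g_{ij}=\frac1{|X_i|}\sum_{u\in X_i}\min\Big\{1,\frac{\dred(u,Y_j)}t\Big\}-\rho_{ij},
\]
and define $g'_{ij}$ symmetrically. Both numbers are non-negative, because $|X_i|,|Y_j|\ge t$. We record the contribution of the small parts by
\[
a=\sum_{X_i\text{ big}}\ \sum_{Y_j\text{ small}}y_j\rho_{ij},\qquad
b=\sum_{Y_j\text{ big}}\ \sum_{X_i\text{ small}}x_i\rho'_{ij},\qquad
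\sigma=\bp\bq-x_*-y_*+a+b.
\]
In the next two displays, $i$ and $j$ run over big parts only. By definition,
\[
\sum_iD_i+\sum_jD'_j=a+b+\sum_{i,j}\big(\rho_{ij}+\rho'_{ij}+g_{ij}+g'_{ij}\big).
\]
The parts cover all but $o(1)t$ vertices, and $r(p+q)-pq=r^2-\bp\bq$. Therefore
\begin{equation}\label{eq:master}
\begin{split}
r^2-\frac mt\approx\sigma&+\sum_{i,j}\big((\rho_{ij}+\rho'_{ij}-1)+g_{ij}+g'_{ij}\big)\\
&+\sum_i(r-D_i-x_i)+\sum_j(r-D'_j-y_j).
\end{split}
\end{equation}
Each sum has at most $r^2$ terms, and by Claim~\ref{cl:own} all of these terms are $\gtrsim0$. It remains to bound $\sigma$.

\begin{claim}\label{cl:small}
Suppose that $p\ge r-1$ and that there are at least $r$ red parts.
\begin{enumerate}[(a)]
\item If $\Kb$ is not admissible, then $y_*\lesssim a$.
\item If $\Kb$ is admissible, then $x_*\lesssim1-(y_*-a)/\max\{1,y_*\}$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $U$ be a random transversal of $r-1$ big red parts, and let $N(U)$ be the set of vertices of $Y_*$ that are blue to $U$. By the union bound,
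\begin{equation}\label{eq:NU}
\E|N(U)|/t\gtrsim y_*-a.
\end{equation}
With all but negligible probability, $U$ is contained in a member of $\Kb$. When this happens, every blue $r$-clique that contains $U$ lies in $\Kb$.

For~(a), it suffices to show that $\E|N(U)|<\gamma t$. Otherwise, $|N(U)|\ge\gamma t/2>m/s$ holds with probability at least $\gamma/(4r^2)$. So for some $U$ contained in a member of $\Kb$, the set $N(U)$ has two vertices in one block. They form a blue $(r+1)$-clique with $U$. Thus $\Kb$ is rich and hence admissible, a contradiction.

For~(b), Claim~\ref{cl:few} gives $p=r-1$, and so $X_*\neq\emptyset$. Put $z(U)=\min\{1,|N(U)|/t\}$, and suppose that $x_*\ge1-\E z(U)$. Extend $U$ to a set $K$ as follows. With probability $z(U)$ add a uniformly random vertex of $N(U)$, and otherwise add a uniformly random vertex of $X_*$. Then each vertex lies in $K$ with probability at most $1/t$, while $K\in\Kb$ with all but negligible probability. This contradicts~\eqref{eq:test}. So $x_*<1-\E z(U)$. Since $z(U)\ge|N(U)|/(t\max\{1,y_*\})$, part~(b) follows from~\eqref{eq:NU}.
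\end{proof}

\begin{claim}\label{cl:sigma}
We have $\sigma\gtrsim0$.
\end{claim}

\begin{proof}
We may assume that $\bp\le\bq$. If $\bp=0$, then $x_*=0$ and $y_*\lesssim a$ by Claims~\ref{cl:few} and~\ref{cl:small}(a), which suffices. So let $\bp\ge1$. Then $x_*<\bp$ and $y_*<\bq$ by Claim~\ref{cl:few}. If $\bp\ge2$, we are done because $\bp\bq\ge\bp+\bq$.

Finally, let $\bp=1$. It is enough to show that $x_*+y_*-a\lesssim\bq$. This is clear if $x_*=0$. Otherwise Claim~\ref{cl:small} applies. If $\Kb$ is not admissible, then $x_*+y_*-a\lesssim x_*<1$. If it is admissible, then
\begin{equation}\label{eq:cases}
x_*+y_*-a\lesssim1\quad\text{if }y_*\le1,\qquad\text{and}\qquad x_*\lesssim a/y_*\quad\text{if }y_*>1.
\end{equation}
Both alternatives give the required bound.
\end{proof}

By~\eqref{eq:master} and Claim~\ref{cl:sigma}, we have $m/t\lesssim r^2$. In the setting of~(i), however, $m/t=r^2/(1-\eta/2)$ and $\gamma\ll\eta$. This contradiction proves Lemma~\ref{lem:components}(i).

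\subsection{The case of near equality}
We turn to~(ii). All components are now admissible, so $\bp,\bq\ge1$ by Claim~\ref{cl:few}. Since $m/t\approx r^2$, every term on the right of~\eqref{eq:master} is $\approx0$. That is, for all big parts $X_i$ and $Y_j$,
\begin{equation}\label{eq:tight}
\sigma\approx0,\quad\rho_{ij}+\rho'_{ij}\approx1,\quad g_{ij}\approx g'_{ij}\approx0,\quad x_i\approx r-D_i,\quad y_j\approx r-D'_j.
\end{equation}
We shall twice use the following fact.
\begin{equation}\label{eq:nomulti}
\begin{minipage}{0.85\textwidth}
There are no $r$ disjoint sets, each of size at least $(2-o(1))t$, such that all but $o(1)t^2$ of the pairs between them are edges of one colour.
\end{minipage}
\end{equation}
Indeed, Lemma~\ref{lem:multi} would give a component that contains a random transversal $K$ of these sets with probability $\approx1$. A cover as in~\eqref{eq:cover} would then satisfy $1\lesssim\E\,w(K)\lesssim1/2$.

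Given a cover $w$, call a vertex $v$ \emph{light} if $w(v)<1/r$. No member of the component consists of light vertices only.

\begin{claim}\label{cl:pq}
We have $p=q=k$.
\end{claim}

\begin{proof}
Suppose otherwise. We may assume that $\bp\le\bq$ and $\bq\ge2$.

First let $\bp=1$, so that $\sigma=(\bq-y_*)+(a-x_*)+b$. We show that $y_*\approx\bq$ and $a\approx0$. If $x_*=0$, this is immediate from $\sigma\approx0$. If $x_*>0$, then~\eqref{eq:cases} applies. The alternative $y_*\le1$ would give $\sigma\gtrsim\bq-1\ge1$, so $y_*>1$ and $x_*\lesssim a/y_*$. All three summands of $\sigma$ are then $\gtrsim0$, and hence $\approx0$. So $y_*\approx\bq\ge2$ and $a\approx x_*\lesssim a/2$, as required.

As $D_i\le q+a$, every big red part has $x_i\gtrsim\bq\ge2$ by~\eqref{eq:tight}. Since $a\approx0$, almost all pairs between these parts and $Y_*$ are blue edges. The $r-1$ big red parts and $Y_*$ thus contradict~\eqref{eq:nomulti}.

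Now let $\bp\ge2$. As $\sigma\approx0$, $x_*<\bp$ and $y_*<\bq$, we must have
\[
\bp=\bq=2,\qquad x_*\approx y_*\approx2,\qquad a\approx b\approx0.
\]
As before, all big parts have size at least $(2-o(1))t$. This situation is symmetric in the colours. We may therefore assume that at least a third of the pairs between $X_*$ and $Y_*$ are blue edges. There are at least two small red parts, so $\Kb$ is defined. Let $w$ be a cover of $\Kb$ as in~\eqref{eq:cover}.

Let $U$ be a random transversal of the $r-2$ big red parts. Use Lemma~\ref{lem:round} to choose small red parts at random, taking $X_i$ with probability $x_i$. With probability $\approx1$ exactly two are chosen. Adding a random transversal of the chosen parts to $U$ thus gives a member of $\Kb$ with probability $\approx1$. Consequently,
\[
1\lesssim\frac{w(V\setminus X_*)}{2t}+\frac{w(X_*)}t\le1-\frac{w(V\setminus X_*)}{2t}.
\]
So all but $o(1)t$ vertices outside $X_*$ are light.

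Choose $u\in X_*$ uniformly and independently of $U$. With probability $\approx1$, the vertices of $U$ are light, the set $U\cup\{u\}$ is contained in a member of $\Kb$, and all but $o(1)t$ vertices of $Y_*$ are blue to $U$. With probability at least $1/5$, the vertex $u$ has at least $|Y_*|/6$ blue neighbours in $Y_*$. Fix an outcome with all these properties.

More than $m/s$ light vertices of $Y_*$ are blue to $U\cup\{u\}$, so two of them, $v$ and $v'$, lie in one block. Then $U\cup\{u,v,v'\}$ is a blue clique whose $r$-subsets lie in $\Kb$. But $U\cup\{v,v'\}$ consists of light vertices, a contradiction.
\end{proof}

Label the big parts $X_1,\dots,X_k$ and $Y_1,\dots,Y_k$, and put $W=X_*\cup Y_*$. Now $\sigma=1-x_*-y_*+a+b$ and $x_*,y_*<1$. If $x_*=0$, then $b=0$. If $x_*>0$, then $b\approx0$ by~\eqref{eq:cases} and $\sigma\approx0$. By symmetry $a\approx0$, and so $x_*+y_*\approx1$.

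Hence $|W|=(1+o(1))t$. Moreover, there are only $o(1)t^2$ red edges between $W$ and the $X_i$, and only $o(1)t^2$ blue edges between $W$ and the $Y_j$. From~\eqref{eq:tight} we also get
\begin{equation}\label{eq:sizes}
x_i\approx1+\sum_{j=1}^k(1-\rho_{ij})\qquad\text{and}\qquad y_j\approx1+\sum_{i=1}^k\rho_{ij}.
\end{equation}

\begin{claim}\label{cl:pure}
For all $i,j\in[k]$ we have $\rho_{ij}(1-\rho_{ij})\approx0$.
\end{claim}

\begin{proof}
Write $\rho=\rho_{ij}$. For $u\in X_i$, let $\rho_u$ be the fraction of $Y_j$ that is joined to $u$ in red. Define $\rho_v$ for $v\in Y_j$ likewise. Let $h_X$ be the average of $\rho_u(1-\rho_u)$ over $X_i$, and let $h_Y$ be the average of $\rho_v(1-\rho_v)$ over $Y_j$.

Choose $u,u'\in X_i$ and $v,v'\in Y_j$ uniformly and independently. If exactly one of $uv$ and $u'v'$ is a red edge, then the same holds for $uv$ and $uv'$, or for $uv'$ and $u'v'$. Comparing probabilities gives $\rho(1-\rho)\le h_X+h_Y$.

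Next, observe that
\[
\min\{1,y_j\rho_u\}-\rho_u=\min\{1-\rho_u,(y_j-1)\rho_u\}\ge\min\{1,y_j-1\}\,\rho_u(1-\rho_u).
\]
By~\eqref{eq:sizes} we have $y_j-1\gtrsim\rho$, and so $g_{ij}\gtrsim\rho h_X$. Since $\rho+\rho'_{ij}\approx1$, almost every pair between $X_i$ and $Y_j$ has exactly one colour. The symmetric argument therefore gives $g'_{ij}\gtrsim(1-\rho)h_Y$. Using~\eqref{eq:tight}, we conclude that
\[
\big(\rho(1-\rho)\big)^2\le\rho h_X+(1-\rho)h_Y\approx0.\qedhere
\]
\end{proof}

Let $A_{ij}$ be red if $\rho_{ij}\approx1$, and blue if $\rho_{ij}\approx0$. Then the other colour has density $\approx0$ between $X_i$ and $Y_j$. By~\eqref{eq:sizes}, we have $x_i\approx e_i$ and $y_j\approx f_j$, with $e_i$ and $f_j$ as in Definition~\ref{def:extremal}.

If row $i$ of $A$ were entirely red, then $y_j\gtrsim2$ for all $j\in[k]$, and the sets $Y_1,\dots,Y_k,X_i\cup W$ would contradict~\eqref{eq:nomulti}. By symmetry, no column is entirely blue. So $A$ is a pattern.

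It remains to examine the edges inside the big parts. Let $\K$ be the blue component that Lemma~\ref{lem:multi} provides for $X_1,\dots,X_k,W$, and let $w$ be a cover of $\K$ as in~\eqref{eq:cover}. Since $x_i\gtrsim2$ for all $i\in[k]$, a random transversal of these $r$ sets shows that
\[
1\lesssim\frac{w(V\setminus W)}{2t}+\frac{w(W)}t\le1-\frac{w(V\setminus W)}{2t}.
\]
So all but $o(1)t$ vertices outside $W$ are light.

Fix $i\in[k]$. Let $U$ be a random transversal of $X_1,\dots,X_k$, let $u$ be its vertex in $X_i$, and choose $u'\in X_i$ uniformly and independently. With probability $\approx1$, the set $U$ is contained in a member of $\K$, the vertex $u'$ is blue to $U\setminus\{u\}$, and all vertices of $U\cup\{u'\}$ are light. In that case $uu'$ is not a blue edge, since otherwise $U\cup\{u'\}\in\K$. Hence $X_i$ contains only $o(1)t^2$ blue edges. Symmetrically, each $Y_j$ contains only $o(1)t^2$ red edges.

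Together with the bound on bad pairs, this shows that only $o(1)t^2$ edges are wrong. As $\gamma\ll\eta$, the graph $\G$ is $\eta$-extremal. This completes the proof of Lemma~\ref{lem:components}.\qed

\section{Allocation: The proof of Lemma~\ref{lem:allocation}}\label{sec:allocation}

Arguments of this type go back to the bandwidth theorem of B\"ottcher, Schacht and Taraz~\cite{BST}. Lang and Sanhueza-Matamala~\cite{LS} developed them for components of cliques.

\begin{proof}[Proof of Lemma~\ref{lem:allocation}]
Write $\nu=\nu(\K)$, and note that $r\nu\le m$. An \emph{ordered clique} is an ordering of a member of $\K$, and a \emph{move} changes one coordinate of an ordered clique to give another. From any ordered clique we can reach some ordering of any member of $\K$ by moves. Inside an $(r+1)$-clique, three moves exchange any two coordinates. So if $\K$ is rich, then every ordered clique can be reached from every other. In both cases, fewer than $m^r$ moves suffice.

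In case~(a), take the order and the colouring of $H$ from the definition of a strip. In case~(b), take the order $0,1,-1,2,-2,\dots$ of $\mathbb Z_n$ and colour the vertices by their residues modulo $r$. In this case every interval $I$ of the order consists of at most two arcs of the cycle, and so it contains at most $|I|/r+2$ vertices of each colour.

We \emph{map a set of vertices by} an ordered clique $(v_1,\dots,v_r)$ if we send its vertices of colour $c$ to $v_c$ for each $c\in[r]$. Suppose that the order is cut into segments of length at least $\beta n$, and that consecutive segments are mapped by ordered cliques that are equal or differ by a move. Then every edge whose ends have colours in $[r]$ is sent to a red edge. Indeed, its ends lie in the same segment or in consecutive ones, and at least one of their two colours is unaffected by the move.

Choose $\ell$ with $\beta\ll1/\ell\ll1/m,\xi$, and cut the order into $\ell$ intervals of almost equal length. Fix a fractional tiling $\omega$ of total weight $\nu$. Independently for each interval, choose a member $K$ of $\K$ with probability $\omega(K)/\nu$. In case~(a), also order it uniformly at random.

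Map each interval by its clique. In case~(a), the expected number of preimages of a given vertex is at most $n/(r\nu)$. In case~(b), we bound the number of preimages by adding $|I|/r+2$ for each interval $I$ whose clique contains the vertex. This bound does not depend on the orderings and has expectation at most $n/(r\nu)+2\ell$. In both cases the variance is $O(n^2/\ell)$. By Chebyshev's inequality, there is an outcome in which every vertex has at most $(1+\xi/2)n/(r\nu)$ preimages.

Finally, we repair the map at the beginning of each interval. Cut off $m^r+2$ segments of length $\lceil\beta n\rceil$, and use them to move from the ordered clique of the previous interval to that of the current one. In case~(b) we accept whichever ordering these moves produce. In case~(a) we start the first interval with two segments mapped by an ordered clique that lies in a red $(r+1)$-clique, and we send the vertices of colour $r+1$ to the additional vertex.

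The result is a homomorphism. At most $\ell(m^r+2)\lceil\beta n\rceil\le\xi n/(2m)$ vertices were affected by the repair, so the required bound holds.
\end{proof}

\section{The extremal case: The proof of Lemma~\ref{lem:extremal}}\label{sec:extremal}

Put $n=rt$, $\ell=2^{6k}$, $c=2^{-\ell}$ and $\zeta=\eta^{1/3}$, so that $\zeta\ll c$. Take a pattern $A$ and sets $X_i$, $Y_j$, $W$ as in Definition~\ref{def:extremal}. Call a vertex \emph{exceptional} if it lies in none of these sets or is incident with more than $\zeta t$ wrong edges. There are at most $\zeta t/2$ exceptional vertices. After removing them from the sets, we have
\[
|X_i|=(e_i\pm\zeta)t,\qquad|Y_j|=(f_j\pm\zeta)t,\qquad|W|=(1\pm\zeta)t.
\]
In particular, each $X_i$ and each $Y_j$ has at least $(2-\zeta)t$ vertices.

We define $2k+1$ \emph{templates}. Each has a colour and is a list of $r$ sets, in which one set, its \emph{base}, may be repeated.
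\begin{itemize}
\item The red template with base $X_i$ lists $X_i$ exactly $e_i$ times, and once each $Y_j$ with $A_{ij}$ red.
\item The blue template with base $Y_j$ lists $Y_j$ exactly $f_j$ times, and once each $X_i$ with $A_{ij}$ blue.
\item The blue template with base $W$ lists each of $W,X_1,\dots,X_k$ once.
\end{itemize}
For any two entries of a list, Figure~\ref{fig:colouring} prescribes the colour of the template. By~\eqref{eq:pattern}, the multiplicities of the bases add up to $r^2$.

An exceptional vertex \emph{fits} a template if, in the colour of the template, it has at least $ct$ neighbours in each listed set other than $W$. We distinguish two cases.

\subsection{Case 1: Fewer than $\ell$ exceptional vertices fit no template}
Assign each non-exceptional vertex to the template whose base contains it. Assign each exceptional vertex to a template that it fits, if there is one. More than $r^2t$ vertices are assigned. So some template, whose base $B$ has multiplicity $e$, receives at least $et$ vertices.

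Select $et$ of these vertices, including all the exceptional ones. This omits at most $2\zeta t$ vertices of $B$. Split the selected vertices into $e$ sets of size $t$, distributing the exceptional ones arbitrarily and the others at random. From each other set in the template, choose $t$ vertices at random. We obtain disjoint sets $V_1,\dots,V_r$ of size $t$.

Consider only edges in the colour of the template. Every non-exceptional vertex in these sets has at least $(1-2\zeta)t$ neighbours in each of the other $r-1$ sets. By Chernoff's bound for the hypergeometric distribution, we may assume that every exceptional vertex in these sets has at least $ct/(2r)$ neighbours in each of the other sets.

Each pair $(V_i,V_j)$ thus has density at least $1-4\zeta$ and is $(\zeta^{1/4},c/(2r))$-super-regular. The graph $C_n^k$ is $r$-partite with classes of size $t$, so Lemma~\ref{lem:blowup} gives a monochromatic copy of it.

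\subsection{Case 2: There is a set $S$ of $\ell$ exceptional vertices that fit no template}
Group the vertices of each $X_i$ according to the colours of their edges to $S$, and let $X'_i$ be a largest group. Then $|X'_i|\ge ct$, and each vertex of $S$ is either red or blue to $X'_i$. Define $Y'_j\subseteq Y_j$ in the same way.

Each vertex of $S$ has one of $4^k$ possible lists of colours to these $2k$ sets. So $4^{2k}$ vertices of $S$ have the same list, and among them there is a monochromatic clique $Q$ of order $2k$.

\begin{claim}\label{cl:two}
The vertices of $Q$ are red to at least two of the sets $X'_i$, and blue to at least two of the sets $Y'_j$.
\end{claim}

\begin{proof}
Let $v\in Q$. If $v$ is red to no $X'_i$, then it fits the template with base $W$. Suppose that it is red to exactly one set $X'_i$. As $v$ does not fit the template with base $X_i$, it is blue to some $Y'_j$ with $A_{ij}$ red. It is also blue to all $X'_{i'}$ with $i'\neq i$, and these include all those with $A_{i'j}$ blue. So $v$ fits the template with base $Y_j$, a contradiction. This proves the first assertion.

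If $v$ is blue to no $Y'_j$, then it fits the template with base $X_i$ whenever it is red to $X'_i$, and we have just seen that such an $i$ exists. The case in which $v$ is blue to exactly one $Y'_j$ is excluded as above, with the colours exchanged.
\end{proof}

The rest of the argument is symmetric in the colours, so assume that $Q$ is red. By Claim~\ref{cl:two}, we may assume that its vertices are red to $X'_1$ and to $X'_2$. We use $Q$ to pass back and forth between the templates with bases $X_1$ and $X_2$.

Place the vertices of $Q$ on two runs of $k$ consecutive positions of the cycle $C_n$, so that the two remaining arcs have almost equal length. No edge of $C_n^k$ joins the two arcs. For $i\in\{1,2\}$, label the positions of the $i$th arc periodically with the list of the template with base $X_i$. Then relabel the first $k$ and the last $k$ positions of this arc with $X'_i$.

Whenever two labelled positions are at distance at most $k$, the prescribed colour between their labels is red. The positions within distance $k$ of $Q$ are labelled $X'_1$ or $X'_2$. The label $X_i$ is used at most $e_it/2+O(k)$ times, and each label $Y_j$ at most $t+O(1)$ times. So at most three quarters of any set $X_i$ or $Y_j$ is needed.

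We now fill each position with an unused vertex from its label, starting with the $4k$ positions labelled $X'_1$ or $X'_2$. At each step, at most $2k\zeta t$ candidates are ruled out by a wrong edge to a non-exceptional vertex that has already been placed within distance $k$. Since $\zeta\ll c$, a suitable vertex is always available. This gives a red copy of $C_n^k$ and completes the proof of Lemma~\ref{lem:extremal}.\qed

\section{Concluding Remarks}\label{sec:remarks}

Theorem~\ref{thm:main} does not determine the additive constant. Its lower bound involves a Ramsey number of complete graphs, so an explicit formula for all $k$ may be out of reach. A formula in terms of such numbers might still exist.

\begin{problem}
Is the lower bound in Theorem~\ref{thm:main} exact when $k+1$ divides $n$ and $n$ is large?
\end{problem}

For powers of cycles whose length is not divisible by $k+1$, we have only obtained the asymptotic value. These graphs have chromatic number $k+2$ when $n$ is large, and our embedding needs a rich component. Lemma~\ref{lem:components}(i) has further extremal colourings, such as $k+1$ equal red cliques with blue edges between them, and we have not classified these.

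\begin{problem}
Show that $R(C_n^k)=(k+1)n+O_k(1)$ for all $k\ge2$ and all $n$.
\end{problem}

Finally, our proof uses in an essential way that an edge between different red parts is almost always blue. It would be interesting to find a substitute for this when there are three or more colours.

\end{document}
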